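\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,mathtools,lmodern}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{nosep}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newenvironment{claimproof}{\begin{proof}[Proof of the claim]}{\end{proof}}
\newcommand{\Prb}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cay}{Cay}

\title{Self-avoiding walks and Alspach's conjecture in arbitrary groups}
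\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An ordering of a finite subset of a group is a \emph{path ordering} if its partial products differ from each other and from the identity. Alspach's conjecture asserts that, in an abelian group, every set of nonzero elements with nonzero sum has a path ordering. It implies the conjectures of Graham and of Alspach and Liversidge. These were recently proved for large sets by Nguyen, Tran and Vu and by Kuang and Wang, who then extended the result to all finite groups.

We prove Alspach's conjecture for all sets above an absolute size, and we do so in every group, finite or infinite: a large finite set of nonidentity elements has a path ordering unless its elements commute and multiply to the identity. For abelian groups without nonzero elements of small order, such as $\F_p$ with $p$ large, we obtain the conjecture for sets of every size. The main new tool is a reweighted self-avoiding walk that spreads out like the simple random walk.
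\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

Let $S$ be a set of $n$ nonidentity elements of a group $G$. Given an ordering $s_1,\ldots,s_n$ of $S$, put $p_0=1$ and $p_i=s_1\cdots s_i$. The ordering is \emph{valid} if $p_1,\ldots,p_n$ are distinct, and it is a \emph{path ordering} if $p_0,p_1,\ldots,p_n$ are distinct.

Gordon~\cite{Gordon} studied path orderings of $S=G\setminus\{1\}$ in 1961, in order to construct complete Latin squares. He settled the abelian case, and large nonabelian groups were treated by M\"uyesser and Pokrovskiy~\cite{MP}. For general subsets there are two main conjectures. The first is due to Graham~\cite{Graham} for $G=\F_p$, and appears in the following form in work of Alspach and Liversidge~\cite{AL}.

\begin{conjecture}\label{conj:valid}
Every set of nonzero elements of a finite abelian group has a valid ordering.
\end{conjecture}

The second is due to Alspach, originally for cyclic groups; see \cite{BH,CMPP}. It implies the first.

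\begin{conjecture}\label{conj:Alspach}
Every set of nonzero elements of a finite abelian group whose sum is nonzero has a path ordering.
\end{conjecture}

Conjecture~\ref{conj:valid} has seen rapid progress. For large primes it follows from the work of Kravitz~\cite{Kravitz}, Bedert and Kravitz~\cite{BK}, M\"uyesser and Pokrovskiy~\cite{MP}, Bedert, Buci\'c, Kravitz, Montgomery and M\"uyesser~\cite{BBKMM}, and Pham and Sauermann~\cite{PS}. Nguyen, Tran and Vu~\cite{NTV} and Kuang and Wang~\cite{KW1} proved it for all sufficiently large sets. For nonabelian groups, approximate versions were obtained in \cite{BFMPY,Wilson}, and sets of size at least $|G|^{1-c}$ were handled in \cite{BBKMM}. The strongest result so far is the following theorem of Kuang and Wang~\cite{KW2}.

\begin{theorem}\label{thm:KW}
Every sufficiently large set of nonidentity elements of a finite group has a valid ordering.
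\end{theorem}

Less is known about Conjecture~\ref{conj:Alspach}. It holds for sets of size at most $20$~\cite{CDFV}, for sets of quasi-polylogarithmic size in $\F_p$~\cite{BK,CD}, and for sets that fill almost the whole group (Theorem~\ref{thm:verydense} below). Kuang and Wang~\cite{KW1} proved it when $S$ contains a dissociated subset of size $C(\log n)^2/\log\log n$, and extended this criterion to abelian quotients in~\cite{KW2}. We are not aware of a proof even for $\F_p$ with $p$ large.

Call $S$ \emph{exceptional} if its elements commute pairwise and have product $1$. Equivalently, every ordering of $S$ has $p_n=1$. An exceptional set has no path ordering. We show that for large sets there is no other obstruction.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be any group, finite or infinite, and let $S\subseteq G\setminus\{1\}$ be a finite set of size at least $C$. Then $S$ has a path ordering if and only if it is not exceptional.
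\end{theorem}

Deleting one element from an exceptional set leaves a set that is not exceptional. Putting that element last gives the following statement, which contains Theorem~\ref{thm:KW} and the main theorem of~\cite{NTV}.

\begin{corollary}\label{cor:seq}
In every group, every finite set of more than $C$ nonidentity elements has an ordering in which $p_0,\ldots,p_n$ are distinct, except that $p_n=p_0$ if the set is exceptional.
\end{corollary}

The size condition in Theorem~\ref{thm:main} cannot be dropped, because the five nonidentity elements of the symmetric group of degree three have no path ordering~\cite{Gordon}. In abelian groups we can drop it when there is no small torsion.

\begin{corollary}\label{cor:torsion}
There is an absolute constant $C'$ such that, in an abelian group whose nonzero elements all have order greater than $C'$, every finite set of nonzero elements with nonzero sum has a path ordering. In particular, Conjecture~\ref{conj:Alspach} holds in full for $\F_p^k$ whenever $p>C'$.
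\end{corollary}

We do not settle Conjecture~\ref{conj:Alspach} for sets of size less than $C$ in groups with small torsion. Our value of $C$ is far too large for a computer check.

The proof does not use the main theorems of \cite{NTV,KW1,KW2}, and it needs neither Fourier analysis nor the structure theory of groups of slow growth used in~\cite{KW2}. Its key new ingredient is Lemma~\ref{lem:walk}, which constructs an almost complete ordering whose partial products are sparse everywhere. When $S$ is concentrated in a small subgroup we adapt the absorption method of~\cite{BBKMM}. In both cases the last elements to be placed go at the \emph{front} of the ordering, which lets us control the total product. Section~\ref{sub:overview} gives an overview.

\medskip
\noindent\textbf{Notation and organization.}
Throughout, $\eps=2^{-20}$ and $n$ is sufficiently large. Asymptotic notation and the phrase ``with high probability'' refer to $n\to\infty$, uniformly in $G$ and $S$. For a function $f$ we write $f(X)=\sum_{x\in X}f(x)$. A subgroup $H$ \emph{misses} the elements of $S\setminus H$. A $p$-random subset contains each element independently with probability $p$.

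The digraph $\Cay(S)$ has vertex set $G$ and an edge $x\to xs$ of colour $s$ for all $x\in G$ and $s\in S$. Paths are directed and do not repeat vertices. A subgraph is \emph{rainbow} if its colours are distinct. A path ordering corresponds to a rainbow path with $n$ edges, whereas a valid ordering corresponds to one with $n-1$ edges. A word is \emph{self-avoiding} if none of its nonempty intervals has product $1$. Inside formulas, a word stands for its product.

Section~\ref{sec:walk} proves Lemma~\ref{lem:walk}. Section~\ref{sec:structure} contains the structural dichotomy and some preparations. Sections~\ref{sec:complete} and~\ref{sec:absorb} treat the two sides of the dichotomy, and Section~\ref{sec:final} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:torsion}.

\section{An occupation estimate and long rainbow paths}\label{sec:walk}

The following lemma finds a rainbow path that uses almost all colours and meets prescribed sets about as rarely as a sparse random set would.

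\begin{lemma}\label{lem:walk}
Fix $C_0$, let $n$ be large in terms of $C_0$, and put $\theta=n^{-\eps/3}$. Let $S\subseteq G\setminus\{1\}$ have size $n$, and suppose that
\begin{equation}\label{eq:spread}
\text{every subgroup of order at most $n^{1+\eps}$ misses more than $n^{1-201\eps}$ elements of $S$.}
\end{equation}
Let $\mathcal Y$ be a family of at most $n^{C_0}$ subsets of $G$, each of size at most $n$, and let $f:G\to[0,\infty)$ be summable. Then $\Cay(S)$ has a rainbow path starting at $1$, with at least $(1-4\theta)n$ edges, whose vertex set $P$ satisfies
\[
f(P\setminus\{1\})\le4\theta f(G)\qquad\text{and}\qquad
|P\cap xY|\le4\theta|Y|+\log^2n\quad\text{for all }x\in G,\ Y\in\mathcal Y.
\]
\end{lemma}

A walk that simply skips colours leading to visited vertices acquires a drift, which is hard to control. We cancel this drift by raising the weight of every vertex that could have been visited but was not. Such reweighting is familiar from the semi-random method~\cite{Kahn}, and the function $\Lambda_t$ below resembles the soft local time of~\cite{PT}.

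\subsection{Expansion and occupation}
For finite $A,X\subseteq G$, put $\partial_AX=\sum_{s\in A}|Xs\setminus X|$. The next proof is a standard argument with symmetry sets; see~\cite{TV}.

\begin{lemma}\label{lem:iso}
Let $A\subseteq G$ have size $m\ge1$, let $M\ge m$ and $0<\alpha\le1/2$, and let $1\le|X|\le M$. If every subgroup of order at most $3|X|/2$ misses more than $\alpha m$ elements of $A$, then $\partial_AX\ge\alpha m^2|X|/(30M)$.
\end{lemma}

\begin{proof}
Put $k=\lfloor9M/m\rfloor+1\le10M/m$ and $B=\{g:|Xg\setminus X|\le|X|/(3k)\}$. Then $1\in B=B^{-1}$. If the conclusion fails, then fewer than $\alpha m$ elements of $A$ lie outside $B$, and in particular $|B|\ge m/2$.

The function $g\mapsto|Xg\setminus X|$ is subadditive, so $|Xg\cap X|\ge2|X|/3$ for every $g\in B^k$. Since $\sum_g|Xg\cap X|=|X|^2$, we get $|B^k|\le3|X|/2$. By hypothesis $B^k$ is not a subgroup, so we can choose $g_i\in B^i\setminus B^{i-1}$ for $1\le i\le k$. Put $g_0=1$. The sets $g_iB$ with $0\le i<k$ and $3\mid i$ are disjoint subsets of $B^k$. Hence $|B^k|\ge km/6>3M/2$, a contradiction.
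\end{proof}

Let $Kf(x)=n^{-1}\sum_{s\in S}f(xs)$. The next lemma says that the simple random walk spends little time in $S^{-1}$, in a form that survives small perturbations of the walk.

\begin{lemma}\label{lem:h}
Assume \eqref{eq:spread}, and put $T=n^{410\eps}$. There is a function $h:G\to[0,T]$ with $h(G)=nT$ and $\one_{S^{-1}}\le h-Kh+3n^{-\eps}$.
\end{lemma}

\begin{proof}
Put $h=\sum_{t\ge0}(1-1/T)^tK^t\one_{S^{-1}}$. Then $0\le h\le T$, $h(G)=nT$, and
\[
\one_{S^{-1}}=h-Kh+Kh/T .
\]
So it suffices to show that $h\le3Tn^{-\eps}$.

Let $M=n^{1+\eps}/2$ and $\phi=n^{-202\eps}/15$. By Lemma~\ref{lem:iso}, $\partial_SX\ge\phi n|X|$ whenever $|X|\le M$. Put $a=nT/M=2Tn^{-\eps}$ and $f=\max\{h-a,0\}$. The support of $f$ has size at most $M$. As in Cheeger's inequality, integrating over the level sets of $f^2$ and applying Cauchy--Schwarz gives
\[
2\phi n\|f\|_2^2\le\sum_{x\in G,\,s\in S}|f(x)^2-f(xs)^2|
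\le\Bigl(4n\|f\|_2^2\sum_{x,s}(f(x)-f(xs))^2\Bigr)^{1/2}.
\]
The last sum equals $2n\langle f,f-Kf\rangle$. On the support of $f$ we have $f-Kf\le h-Kh\le\one_{S^{-1}}$. Therefore
\[
\tfrac12\phi^2\|f\|_2^2\le\langle f,f-Kf\rangle\le\langle f,\one_{S^{-1}}\rangle\le\sqrt n\,\|f\|_2 .
\]
It follows that $Kf\le\|f\|_2/\sqrt n\le2\phi^{-2}$ pointwise, and so $h\le1+Kh\le1+a+2\phi^{-2}\le3Tn^{-\eps}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:walk}}
Since $G$ may be huge or infinite, we use the union bound in the following form.

\begin{observation}\label{obs:active}
Consider a random process with finitely many outcomes. Suppose that each index $i$ is \emph{activated} at a stopping time, possibly never, and that an event $E_i$ can occur only if $i$ is activated. Suppose that at most $Q$ indices are activated in every outcome, and that $E_i$ has probability at most $\delta$ conditional on the history up to its activation. Then $\Prb(\bigcup_iE_i)\le\delta\sum_i\Prb(i\text{ is activated})\le Q\delta$.
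\end{observation}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
Put $\kappa=1-\theta$. At time $t$ we have a path with vertex set $P_t$ and last vertex $X_t$, a set $U_t$ of $n-t$ colours not yet drawn, and a function $\Lambda_t$ on $G$. Initially $P_0=\{1\}$, $U_0=S$ and $\Lambda_0=0$. Define weights
\[
u_t(s)=\frac n{n-t}\one_{\{s\in U_t\}},\qquad
w_t(y)=\frac{\one_{\{y\notin P_t\}}}{1-\Lambda_t(y)}.
\]
In one step, we draw $s\in U_t$ uniformly and remove it from $U_t$. With probability $\kappa w_t(X_ts)$ we extend the path to $X_ts$; otherwise we stay at $X_t$. In either case we set
\[
\Lambda_{t+1}=\Lambda_t+\frac\kappa{n-t}\one_{X_tU_t}.
\]
The conditional probability that $y$ is added in this step is
\begin{equation}\label{eq:pi}
\pi_t(y)=w_t(y)\bigl(\Lambda_{t+1}(y)-\Lambda_t(y)\bigr).
\end{equation}
For $y\notin P_t$ this gives $1-\pi_t(y)=(1-\Lambda_{t+1}(y))/(1-\Lambda_t(y))$. Hence $w_t(y)$ is a martingale, as is $u_t(s)$.

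Take $h$ and $T$ from Lemma~\ref{lem:h}. For $z\in G$ define $\psi_z:S\to[0,1]$ by $\psi_z(s)=h(zs)/T$. Let $\Psi$ consist of the constant function $1$ and those $\psi_z$ whose maximum exceeds $1/n$. Since $h(G)=nT$, we have $|\Psi|\le n^3+1$. We stop at time $\lfloor(1-\theta)n\rfloor$, or as soon as one of the following conditions fails.
\begin{enumerate}[label=(W\arabic*)]
\item $\Lambda_t(y)\le\theta/2$ for all $y\in G$.
\item $\bigl|\sum_{s\in S}\psi(s)\bigl(u_t(s)w_t(xs)-1\bigr)\bigr|\le n^{0.6}$ for all $x\in G$ and $\psi\in\Psi$.
\item There have never been more than $n^{0.1}$ consecutive steps without a move.
\end{enumerate}
Up to and including the stopping time, $\Lambda_t\le\theta$, $w_t\le1/\kappa\le2$ and $u_t\le1/\theta$, so the process is well defined. Also $\sum_su_t(s)=n$, so the inequality in (W2) holds automatically for $\psi_z\notin\Psi$. All martingales below are stopped with the process.

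\begin{claim}
With high probability, (W2) never fails.
\end{claim}

\begin{claimproof}
Split the sum in (W2) as $M_t+D_t$, where
\[
M_t=\sum_s\psi(s)(u_t(s)-1),\qquad D_t=\sum_s\psi(s)u_t(s)(w_t(xs)-1).
\]
In one step, at most one colour weight and one vertex weight drop to zero, and every other weight is multiplied by $1+O(1/(\theta n))$. So both sums have increments $O(1/\theta)$. The sum $M_t$ is a martingale and does not depend on $x$.

To bound the drift of $D_t$, fix $s\in U_t$ and put $a=1/(n-t)$ and $b=\pi_t(xs)\le a$. The conditional expectation of $u_{t+1}(s)w_{t+1}(xs)$ is
\[
u_t(s)w_t(xs)\cdot\frac{\Prb(s\text{ is not drawn and }xs\text{ is not added})}{(1-a)(1-b)}.
\]
If $x\ne X_t$, then drawing $s$ and adding $xs$ are disjoint events, and the fraction is $1+O(a^2)$. If $x=X_t$, the fraction is $1+O(a)$, and by (W3) this happens in at most $n^{0.1}+1$ steps. The conditional drifts of $D_t$ thus have total absolute value $O(\theta^{-2}+n^{0.1}/\theta)\le n^{0.2}$.

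Activate $x$ at the first time when $xS$ meets $\{1\}\cup X_tS$. Up to and including that time, $|D_t|\le1$. At most $n^3+n$ vertices are activated. By Azuma's inequality, the probability that $M_t$, or the martingale part of $D_t$ after activation, ever moves by $n^{0.6}/3$ is at most $\exp(-n^{0.1})$. The claim follows from Observation~\ref{obs:active}.
\end{claimproof}

While (W2) holds, the probability of moving is $(\kappa/n)\sum_su_t(s)w_t(X_ts)\ge1-2\theta$. So with high probability (W3) never fails, and at most $2.5\,\theta n$ steps are made without a move.

\begin{claim}
With high probability, (W1) never fails.
\end{claim}

\begin{claimproof}
Fix $y\in G$ and write $z=y^{-1}X_t$. Before the stopping time, (W2) and Lemma~\ref{lem:h} show that the conditional expectation of $h(y^{-1}X_{t+1})-h(y^{-1}X_t)$ is
\begin{align*}
\frac\kappa n\sum_su_t(s)w_t(X_ts)\bigl(h(zs)-h(z)\bigr)
&\le\kappa\bigl(Kh(z)-h(z)\bigr)+2Tn^{-0.4}\\
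&\le-\kappa\one_{\{y\in X_tS\}}+4n^{-\eps}.
\end{align*}
Activate $y$ at the first time when $y\in X_tS$; at most $n^2$ vertices are activated. Sum the last inequality from that time on. By Azuma's inequality and Observation~\ref{obs:active}, with high probability every $y$ satisfies
\[
\kappa\,\bigl|\{t\text{ before stopping}:y\in X_tS\}\bigr|\le T+4n^{1-\eps}+n^{0.6}\le5n^{1-\eps}.
\]
Then $\Lambda_t(y)\le5n^{1-\eps}/(\theta n)=5\theta^2<\theta/2$ throughout.
\end{claimproof}

With high probability the process therefore runs to the end, and produces a rainbow path with at least $(1-4\theta)n$ edges. Let $P$ be the final vertex set.

By \eqref{eq:pi}, we always have $\sum_t\pi_t(y)\le2\theta$. Hence $\Ex f(P\setminus\{1\})\le2\theta f(G)$, and the bound on $f$ holds with probability at least $1/2$. For $x\in G$ and $Y\in\mathcal Y$, the process
\[
\exp\Bigl(|(P_t\setminus\{1\})\cap xY|-2\sum_{i<t}\pi_i(xY)\Bigr)
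\]
is a supermartingale, and it equals $1$ until $xY$ first meets $X_tS$. Activate $(x,Y)$ at that time; at most $n^{C_0+3}$ pairs are activated. By Markov's inequality, the required bound on $|P\cap xY|$ fails with conditional probability at most $\exp(1-\log^2n)$. Observation~\ref{obs:active} completes the proof.
\end{proof}

\section{Structure and random reserves}\label{sec:structure}

From now on, $S\subseteq G\setminus\{1\}$ is a set of size $n$ that is not exceptional.

\begin{definition}
The set $S$ is \emph{diffuse} if every subgroup of order at most $n^{1+\eps}$ misses more than $n^{1-200\eps}$ of its elements.
\end{definition}

\subsection{Overview of the proof of Theorem~\ref{thm:main}}\label{sub:overview}
We construct two orderings in which no nonempty proper interval has product $1$, and arrange that their total products are not both $1$.

\smallskip
\noindent\emph{The diffuse case.} We set aside several random sets of colours, called reserves, and apply Lemma~\ref{lem:walk} to the rest. The unused colours are appended in short blocks, joined by colours from the first reserve. What is left of that reserve is appended with the help of a smaller reserve, and so on. The same method cannot place the last reserve, since in an abelian group the last vertex of the path is forced. We put most of that reserve in front of the path, in random order. The region this will explore is known in advance, and the earlier stages keep away from it.

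\smallskip
\noindent\emph{The dense case.} Otherwise almost all of $S$ lies in a small subgroup $H$, on which its Cayley digraph expands. We use most colours in one or two cosets of $H$ by means of rainbow matchings. An absorber then takes all remaining colours but one, and this last colour is placed first. Sets that fill almost all of $H$ are covered by a known theorem.

\subsection{Structure decomposition}

\begin{lemma}\label{lem:structure}
If $S$ is not diffuse, there is a subgroup $H$ of order at most $n^{1+\eps}$ such that $|S\setminus H|\le n^{1-199\eps}$ and every proper subgroup of $H$ misses more than $n^{1-200\eps}$ elements of $S\cap H$.
\end{lemma}

\begin{proof}
Start with a subgroup showing that $S$ is not diffuse. As long as possible, pass to a proper subgroup that loses at most $n^{1-200\eps}$ further elements of $S$. This can be done at most $2\log_2n$ times.
\end{proof}

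The total product is controlled by the following device.

\begin{definition}
A \emph{switch} is a pair of words $\omega_1,\omega_2$ of the following kind. If no ordering of $S$ has product $1$, both words are empty. Otherwise $\omega_1=xy$ and $\omega_2=yx$, where $x,y\in S$ do not commute.
\end{definition}

A switch exists because $S$ is not exceptional, and its words are self-avoiding.

\begin{observation}\label{obs:switch}
Suppose that $U\omega_1V$ and $U\omega_2V$ are orderings of $S$ in which no nonempty proper interval has product $1$. Their total products cannot both be $1$, so one of them is a path ordering.
\end{observation}

\begin{lemma}\label{lem:bridge}
If $H\le G$ and $S\not\subseteq H$, there is a switch that does not use all elements of $S\setminus H$.
\end{lemma}

\begin{proof}
We may assume that some ordering has product $1$, which forces $|S\setminus H|\ge2$. The statement can then fail only if $S\setminus H=\{x,y\}$ and $\{x,y\}$ is the only noncommuting pair in $S$. In that case $xy$ or $yx$ lies in $\langle S\cap H\rangle$, and so commutes with $x$. Thus $x$ commutes with $y$, a contradiction.
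\end{proof}

\subsection{Random reserves}
For a finite set $A\subseteq G$, let $\nu_{A,j}$ be the law of the product of a uniformly random sequence of $j$ distinct elements of $A$. Its values are at most $1/(|A|-j+1)$. The second bound below is from Kuang and Wang~\cite[Lemma~2.1(iii)]{KW2}; we recall the short proof.

\begin{lemma}\label{lem:collision}
Let $A$ be a uniformly random $a$-subset of a finite set $D\subseteq G$, and let $1\le j\le a\le|D|/4$. Then
\[
\Ex\,\nu_{A,j}(1)\le\frac2{|D|}\qquad\text{and}\qquad
\Ex\|\nu_{A,j}\|_2^2\le\binom aj^{-1}+\frac2{|D|}.
\]
\end{lemma}

\begin{proof}
An equation in which an unknown occurs exactly once determines that unknown. For the first bound, reveal all factors but one. The second expectation is the probability that two independent sequences from $A$ have the same product. They use the same set of letters with probability $\binom aj^{-1}$. Otherwise some letter occurs in only one of them, and we reveal that letter last.
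\end{proof}

In the diffuse case we use the parameters
\[
\beta=\eps/4,\qquad k=\lceil200/\beta\rceil,\qquad r=\lfloor n^{\beta/10}\rfloor,\qquad v=\lfloor r^{1/10}\rfloor.
\]
Let $m$ be least with $2^{m-1}v\ge n^{1-\beta}$. Put $r_i=2^{m-i}v$ for $1\le i\le m$, and $r_{m+1}=r$. Then $m=O(\log n)$ and $r_1+\cdots+r_m\le4n^{1-\beta}$.

\begin{lemma}\label{lem:reserves}
Let $S$ be diffuse, and fix a switch. The elements of $S$ outside the switch have a partition $S_0\sqcup R_1\sqcup\cdots\sqcup R_{m+1}$ with $|R_i|=r_i$ such that, writing $R=R_{m+1}$, the following hold.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item Every subgroup of order at most $n^{1+\eps}$ misses more than $n^{1-200\eps}/2$ elements of $S_0$.
\item $\nu_{R_i,k}(Z)\le n^{-\beta/5}$ for every $i$ and every $Z\subseteq G$ with $|Z|\le2n^{1-\beta/2}$.
\item $\sum_{j=1}^r\nu_{R,j}(1)\le r^{-2}$.
\item $\sum_{a=r-3v}^r\sum_{j=1}^{a-1}\Ex_A\|\nu_{A,j}\|_2\le r^{-1/4}$, where $A$ is a uniformly random $a$-subset of $R$.
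\end{enumerate}
\end{lemma}

\begin{proof}
We show that a uniformly random partition has each property with high probability.

For (R1), it suffices to consider subgroups generated by elements of $S$. Each of these is generated by at most $2\log_2n$ elements of $S$, so there are $\exp(O(\log^2n))$ of them. The hypergeometric Chernoff bound and a union bound give (R1).

Since $\binom vk\ge n$, Lemma~\ref{lem:collision} and Markov's inequality show that $\|\nu_{R_i,k}\|_2^2\le(\log n)^2/n$ for all $i$. Then (R2) follows by Cauchy--Schwarz.

The sum in (R3) has expectation $O(r/n)$. Since $\sum_{j=1}^{a-1}\binom aj^{-1/2}=O(a^{-1/2})$, Lemma~\ref{lem:collision} and Jensen's inequality bound the expectation of the sum in (R4) by $O(vr^{-1/2}+vrn^{-1/2})=O(r^{-2/5})$. Markov's inequality gives both properties.
\end{proof}

\section{Completing the path}\label{sec:complete}

The use of shrinking reserves below follows the idea of iterative absorption~\cite{BGKLMO}. Keeping the endpoint away from the earlier path is an idea used in \cite{BFMPY,BBKMM}, and inserting blocks into a random ordering of a reserve is used in \cite{KW1,KW2}.

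\begin{proposition}\label{prop:diffuse}
If $S$ is diffuse, then it has a path ordering.
\end{proposition}

\begin{proof}
Fix a switch and a partition as in Lemma~\ref{lem:reserves}, and put $\ell=100k^2$. Define
\[
f(y)=\sum_{j=1}^r\nu_{R,j}(y^{-1}),\qquad Q=\{y:f(y)\ge n^{\beta-1}/200\}.
\]
Thus $f(y)$ is the expected number of visits to $y$ by a random ordering of $R$ run backwards from $1$. We have $f(G)=r$ and $|Q|\le200rn^{1-\beta}$. For finite $O\subseteq G$, put
\[
\Phi_O(x)=\sum_{i=1}^{m+1}\sum_{j=1}^k\nu_{R_i,j}(x^{-1}O),\qquad Z(O)=\{x:\Phi_O(x)>1/20\}.
\]
Since $\sum_x\Phi_O(x)=k(m+1)|O|$, we have
\begin{equation}\label{eq:unsafe}
|Z(O)|\le n^{1-\beta/2}\qquad\text{whenever }|O|\le205rn^{1-\beta}.
\end{equation}

By (R1), Lemma~\ref{lem:walk} applies to $S_0$. Use the function $f$, and let $\mathcal Y$ consist of $Z(Q)$ and all sets $R_iy$, where $y$ is a product of at most $\ell$ elements of $S$. The resulting path omits at most $n^{1-\beta}/10$ colours of $S_0$ and has at most $n^{1-\beta}/2$ vertices in $Z(Q)$. Cut it off at its last vertex outside $Z(Q)$, and let $P_1$ be the remaining vertex set. This path omits at most $n^{1-\beta}$ colours of $S_0$. By (R3) and the lemma,
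\begin{equation}\label{eq:P1}
f(P_1)=o(1),\qquad|P_1\cap xR_iy|\le n^{-\beta}r_i+\log^2n
\end{equation}
for all $x\in G$, all $i$, and all $y$ as above.

\begin{claim}\label{cl:cover}
The path extends to a rainbow path that uses only colours in $S_0\cup R_1\cup\cdots\cup R_m$ and omits at most $2v$ of them. Moreover, its set $P_2$ of new vertices is disjoint from $Q$, and its last vertex $x$ satisfies $\Phi_{Q\cup P_2}(x)\le1/10$.
\end{claim}

\begin{claimproof}
We extend the path in rounds $i=1,\ldots,m$, maintaining the last two properties. They hold initially, with $P_2=\varnothing$. At all times $|P_2|\le5n^{1-\beta}$, so \eqref{eq:unsafe} applies to $O=Q\cup P_2$.

In round $i$, the unused colours of $S_0\cup R_1\cup\cdots\cup R_{i-1}$ are \emph{pending}. We maintain that there are at most $3r_i$ of them. While at least $2\ell$ colours are pending, greedily form a self-avoiding word $w$ from $\ell$ of them. We will append $\rho_1\cdots\rho_kw$, where $\rho_1,\ldots,\rho_k$ is a uniformly random sequence of distinct elements of $R_i$. Let $x$ be the current endpoint. Consider the following bad events.
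\begin{enumerate}[label=(\roman*)]
\item Some $\rho_j$ has been used before. At most $3r_ik/\ell$ colours of $R_i$ have been used, so this has probability at most $3k^2/\ell=0.03$.
\item Some $x\rho_1\cdots\rho_j$ lies in $O$. This has probability at most $\Phi_O(x)\le0.1$.
\item A new vertex lies in $P_1$. Each new vertex has the form $x'\rho_jy$, where $x'$ is determined by the earlier letters and $y$ is a prefix of $w$. By \eqref{eq:P1}, the probability is $o(1)$.
\item Two new vertices coincide. The interval between them must contain some $\rho_j$, so the probability is $O(1/r_i)$.
\item A vertex reached along $w$ lies in $O$, or the new endpoint lies in $Z(O)$. This confines $\rho_1\cdots\rho_k$ to a set of size at most $\ell|O|+|Z(O)|\le2n^{1-\beta/2}$. By (R2), the probability is $o(1)$.
\end{enumerate}
Choose a sequence avoiding all five events. Adding the $k+\ell$ new vertices to $O$ increases $\Phi_O$ by at most $(k+\ell)k(m+1)/(v-k)<1/20$ at every point. So both properties persist.

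At the end of round $i$, at most $r_i+2\ell$ colours of $S_0\cup R_1\cup\cdots\cup R_i$ are unused. This is at most $3r_{i+1}$ if $i<m$, and at most $2v$ if $i=m$.
\end{claimproof}

Let $\Pi$ be the colour word of this path, and let $c_1,\ldots,c_b$ be the omitted colours, where $b\le2v$. Since $P_2$ avoids $Q$, we have $f(P_2)\le1/40$. Put $q=k+b+1\le3v$, and let $\rho_1,\ldots,\rho_r$ be a uniformly random ordering of $R$. For $\omega\in\{\omega_1,\omega_2\}$, consider the following ordering of $S$:
\[
\underbrace{\rho_{q+1}\cdots\rho_r}_{\text{front}}\ \Pi\ 
\underbrace{\rho_1\cdots\rho_k\,c_1\rho_{k+1}\,c_2\rho_{k+2}\cdots c_b\rho_{k+b}\,\omega\rho_q}_{\text{back}}.
\]
Place its walk so that $\Pi$ starts at $1$. The \emph{front vertices} are $Y_j=(\rho_{r-j+1}\cdots\rho_r)^{-1}$ for $1\le j\le r-q$. There are at most $5v$ \emph{back vertices}, namely those after the endpoint $x$ of $\Pi$.

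\begin{claim}
With probability at least $7/8-o(1)$, the vertices of this walk are distinct, except possibly for the first and the last.
\end{claim}

\begin{claimproof}
The probability that a front vertex lies in $P_1\cup P_2$ is at most $f(P_1\cup P_2)\le1/40+o(1)$. By (R3), two front vertices coincide with probability at most $r\sum_j\nu_{R,j}(1)\le1/r$.

As in (iii) and (iv) above, some back vertex lies in $P_1$ with probability $O(v\log^2n/r)$, and two back vertices coincide with probability $O(v^2/r)$. The probability that one of the first $k$ back vertices lies in $P_2$ is at most $\Phi_{Q\cup P_2}(x)\le1/10$. For a later back vertex, condition on $\rho_{k+1},\ldots,\rho_q$. The law of $\rho_1\cdots\rho_k$ is then at most $2\nu_{R,k}$. By (R2), the later back vertices contribute $O(vn^{-\beta/5})$ in total.

It remains to compare a back vertex $X$ with a front vertex $Y_j$. Say that $X$ has \emph{rank} $i$ if the letters of $R$ between $x$ and $X$ are $\rho_1,\ldots,\rho_i$. Each rank occurs at most three times, and only the last vertex has rank $q$. Condition on $\rho_1,\ldots,\rho_i$. This fixes $X$, and $Y_j^{-1}$ then has law $\nu_{A,j}$, where $A=R\setminus\{\rho_1,\ldots,\rho_i\}$. The set $A$ is a uniformly random subset of $R$ of size $a=r-i$, so
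\[
\Prb(X=Y_j)\le\Ex_A\|\nu_{A,j}\|_2 .
\]
We have $j\le r-q\le a$, and $j=a$ only when $Y_j$ is the first vertex and $X$ is the last. By (R4), all other pairs contribute at most $3r^{-1/4}$. Adding these bounds proves the claim.
\end{claimproof}

Some ordering of $R$ therefore works for both $\omega_1$ and $\omega_2$, and Observation~\ref{obs:switch} gives a path ordering.
\end{proof}

\section{Absorption}\label{sec:absorb}

This section treats sets that are not diffuse. The absorber, made of colour pairs with a common product, comes from~\cite{BBKMM}. The use of two cosets follows~\cite{NTV}. We change the final step so that no colour is lost, and we let the absorber also take the elements outside the subgroup.

\subsection{Tools}
We use three results from the literature.

\begin{theorem}[{\cite{MP}; \cite[Theorem~7.1 and Appendix~A]{BBKMM}}]\label{thm:verydense}
Let $H$ be a group of sufficiently large order $N$, and let $A\subseteq H\setminus\{1\}$ have size at least $N-N^{1-\eps}$. Unless $H$ is abelian and the product of $A$ is $1$, the digraph $\Cay(A)$ has a rainbow path with $|A|$ edges.
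\end{theorem}

The statement in \cite{BBKMM} records only a path with $|A|-1$ edges. Its proof in Appendix~A of that paper, which rests on~\cite{MP}, constructs a path with $|A|$ edges and discards a colour only in the abelian zero-sum case.

\begin{theorem}[Molloy and Reed~\cite{MR}]\label{thm:MR}
The edges of a linear $3$-uniform hypergraph of maximum degree at most $\Delta$ can be partitioned into $\Delta+O(\Delta^{2/3}\log^4\Delta)$ matchings.
\end{theorem}

\begin{lemma}[Montgomery~\cite{Mont}; see {\cite[Proposition~9.3]{BBKMM}}]\label{lem:template}
For large $t$ and $1\le\ell\le t$, there is a bipartite graph of maximum degree at most $100$, with parts $\{1,\ldots,3t\}$ and $Y\sqcup Z$, where $|Y|=2t$ and $|Z|=t+\ell$, that has a perfect matching after the deletion of any $\ell$ vertices of $Z$.
\end{lemma}

We also need a direct consequence of McDiarmid's inequality.

\begin{observation}\label{obs:sample}
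Let $O_1,\ldots,O_m$ be sets of size at most $d$, with no element in more than $d$ of them. With probability at least $1-\exp(-p^{2d}m/(2d^2))$, a $p$-random set contains at least $p^dm/2$ of them.
\end{observation}

\subsection{Rainbow matchings and short connections}
The next two lemmas are variants of statements in \cite{MP,BFMPY,BBKMM}. We prove the versions we need.

\begin{lemma}\label{lem:matching}
Let $H$ be a group of large order $N$, let $m$ be an integer with $N^{0.94}\le m\le N/2$, and put $\delta=N^{-1/20}$. Independently put each element of $H$ into $X$ with probability $m/N$, into $Y$ with probability $m/N$, or into neither. With probability at least $1-N^{-2}$, we have $|X|,|Y|\le(1+\delta)m$, and for every $B\subseteq H\setminus\{1\}$ of size $m$ there is a rainbow matching in $\Cay(B)$ with at least $(1-4\delta)m$ edges from $X$ to $Y$.
\end{lemma}

\begin{proof}
Put $\Delta=m^2/N\ge N^{0.88}$. By McDiarmid's inequality, with the stated probability, $|X|$ and $|Y|$ are $m\pm N^{0.55}$, and $|Xc\cap Y|$, $|Xc\cap X|$ and $|Yc\cap Y|$ are $\Delta\pm N^{0.55}$ for all $c\ne1$. Fix such an outcome and a set $B$.

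Consider the linear hypergraph on the disjoint union of $X$, $B$ and $Y$ whose edges are the triples $(x,c,xc)$. Every $c\in B$ has degree $\Delta\pm N^{0.55}$. Expanding the square gives
\[
\sum_{x\in H}\bigl(|xB\cap Y|-\Delta\bigr)^2
=\sum_{c,c'\in B}|Yc^{-1}\cap Yc'^{-1}|-2\Delta m|Y|+\Delta m^2=O(m^2N^{0.55}),
\]
and the same bound holds with $|xB^{-1}\cap X|$ in place of $|xB\cap Y|$. A degree $d>(1+\delta)\Delta$ satisfies $d\le2(d-\Delta)^2/(\delta^2\Delta)$. So deleting all vertices of such degree removes $O(m^2N^{0.55}/(\delta^2\Delta))=o(\delta m\Delta)$ edges, and at least $(1-2\delta)m\Delta$ edges remain. Theorem~\ref{thm:MR} splits these into at most $(1+2\delta)\Delta$ matchings. Take the largest.
\end{proof}

For the rest of the section, $H$ is a subgroup as in Lemma~\ref{lem:structure}. We write
\[
N=|H|,\qquad A=S\cap H,\qquad J=S\setminus H,\qquad p=N^{-\eps}/10\ge n^{-1.01\eps}.
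\]

\begin{lemma}\label{lem:connect}
There is a set $D\subseteq A$ of size at most $2n^{0.99}$ such that a $p$-random set $V\subseteq H$ has the following property with high probability. Given distinct $x,y\in H$ and at most $n^{0.96}$ forbidden vertices and colours, there is a rainbow path from $x$ to $y$ of length at most $n^{0.001}$ whose colours lie in $D$, whose internal vertices lie in $V$, and which has no forbidden colour or internal vertex.
\end{lemma}

\begin{proof}
Put $d=n^{1-203\eps}$. Lemma~\ref{lem:iso}, applied in $H$ with $M=N$, gives $\partial_AX\ge n^{1-201\eps}|X|/60$ for $|X|\le N/2$. Since $\partial_AX=\partial_A(H\setminus X)$, it follows that
\begin{equation}\label{eq:cut}
\partial_AX\ge2d(N-|X|)\qquad\text{for all $X\subseteq H$ with }|X|\ge n/4 .
\end{equation}
Let $X_0$ be the set of $g\ne1$ with at least $d$ representations $g=ss'$ by distinct $s,s'\in A$. Counting pairs gives $|A|(|A|-2)\le|X_0||A|+dN$, so $|X_0|\ge n/4$. Obtain $X_{i+1}$ from $X_i$ by adding every $g$ such that $gs^{-1}\in X_i$ for at least $d$ elements $s\in A$. By \eqref{eq:cut}, $|X_{i+1}\setminus X_i|\ge(d/n)(N-|X_i|)$. Hence $X_i=H$ for some $i\le n^{0.001}-2$.

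We give each $g\in H$ at least $d$ \emph{options}. For $g\in X_0$, an option is a representation $g=ss'$ as above; it has colours $s,s'$ and predecessor $s$. For $g\in X_{i+1}\setminus X_i$, an option is a colour $s$ with $gs^{-1}\in X_i$; its predecessor is $gs^{-1}$. The options of $g$ have distinct predecessors, and each colour occurs in at most two of them.

Applying Observation~\ref{obs:sample} to an $n^{-0.01}$-random subset of $A$, we find $D$ such that every $g$ has at least $n^{-0.02}d/2$ options with colours in $D$. By the same observation, with high probability the following holds for all $x,g\in H$: at least $n^{0.97}$ of these options have a predecessor $g'$ with $xg'\in V$.

Now build the path backwards from $y$. At the vertex $xg$, choose such an option for which $xg'\ne x$, and neither $xg'$ nor the colours are forbidden or already used. Only $O(n^{0.96})$ options are excluded. Each step leads to a set $X_i$ of smaller index, and an option for $g\in X_0$ completes the path.
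\end{proof}

\subsection{Sets concentrated in a subgroup}

\begin{proposition}\label{prop:dense}
If $J\ne\varnothing$ or $n\le N-N^{1-\eps}$, then $S$ has a path ordering.
\end{proposition}

\begin{proof}
Put $t=\lfloor n^{1-110\eps}\rfloor$ and $\ell=\lfloor n^{1-120\eps}\rfloor$. In this proof, $k=\lfloor n^{1/20}\rfloor$.

If $J=\varnothing$, fix any switch and put $x_0=1$. Otherwise use Lemma~\ref{lem:bridge} to fix a switch and an element $x_0\in J$ outside it. Put $\Omega=H\cup x_0H$, and let $e\in\{1,2\}$ be the number of cosets in $\Omega$. Choose $v_0\in H$ so that
\[
F_0=\{v_0\sigma^{-1}:\sigma\text{ is a possibly empty suffix of $\omega_1$ or $\omega_2$}\}
\]
contains neither $1$ nor $x_0$, and put $F=F_0\cup\{1,x_0\}$.

Take $D$ from Lemma~\ref{lem:connect}. Let $A'$ be $A\setminus D$ with the letters of the switch removed, so $|A'|=(1-o(1))n$. By averaging, some $g\in H\setminus\{1\}$ equals $ab$ for at least $n^{1-\eps}/2$ pairs $(a,b)$ of distinct elements of $A'$. Each such pair shares a colour with at most two others. So we can choose a family $\mathcal P$ of $3t+\ell$ disjoint pairs with product $g$. Identify $\mathcal P$ with $Y\sqcup Z$ in Lemma~\ref{lem:template}, and call the pairs in $Z$ \emph{flexible}. For $i\le3t$, let $\mathcal P_i$ be the neighbourhood of $i$, and put
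\[
\Theta_i=\{1,g\}\cup\{a:(a,b)\in\mathcal P_i\},\qquad\text{so that }|\Theta_i|\le102 .
\]

Let $m=\lfloor(|A'|-9t-2\ell)/(ek)\rfloor$. Independently put each vertex of $\Omega$ into at most one of the classes $V_W,V_C,V_T,V_0,\ldots,V_k$. Each of the first three has probability $p$, and each of the others has probability $m/N$. These probabilities sum to at most $1$: we have $km/N\le1-10p$ if $e=1$, and $km/N\le1/2$ if $e=2$.

Let $x\in G$, and let $\sigma$ be a word of at most two letters from $S$. A flexible pair $(a,b)$ \emph{fits} $(x,\sigma)$ if $V_T\cup(G\setminus\Omega)$ contains all the vertices
\begin{equation}\label{eq:fit}
xa\sigma'\quad(\sigma'\text{ a possibly empty prefix of }\sigma),\qquad
v_0\omega_1^{-1}b^{-1},\qquad v_0\omega_2^{-1}b^{-1}.
\end{equation}

\begin{claim}
With high probability, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item In each coset of $\Omega$, the conclusion of Lemma~\ref{lem:matching} holds for $V_{j-1},V_j$ and all $1\le j\le k$, and the conclusion of Lemma~\ref{lem:connect} holds for $V_C$.
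\item For all $x\in H$ and $i\le3t$, at least $n^{1-105\eps}$ colours $s\in A'$ satisfy $xs\Theta_i\subseteq V_W$.
\item For every $(x,\sigma)$, at least $n^{1-117\eps}$ flexible pairs fit $(x,\sigma)$.
\end{enumerate}
\end{claim}

\begin{claimproof}
Part (a) follows from the two lemmas by left translation. Parts (b) and (c) follow from Observation~\ref{obs:sample}, with $d=102$ and $d=5$, and a union bound. For (c) we apply it to the vertices in \eqref{eq:fit} that lie in $\Omega$. Only polynomially many pairs $(x,\sigma)$ have some vertex $xa\sigma'$ in $\Omega$, and all other pairs impose one and the same condition.
\end{claimproof}

Fix such an outcome. We build a path from $v_0$ in three parts.

\smallskip
\noindent\emph{The flexible part.} Start at $x=v_0$. For $i=1,\ldots,3t$, choose by (b) a colour $s\in A'$ with $xs\Theta_i\subseteq V_W$. We require that $s$ is new and lies in no pair of $\mathcal P$, and that $xs\Theta_i$ avoids $F$ and the sets chosen earlier. This excludes only $O(t)$ colours. Add the edge $x\to xs$, and continue from $xsg$. The \emph{gap} from $xs$ to $xsg$ can later be filled by $xs\to xsa\to xsg$, for any $(a,b)\in\mathcal P_i$.

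\smallskip
\noindent\emph{The main part.} Exactly $|A'|-9t-2\ell$ colours of $A'$ are neither used nor in a pair. Choose $ek$ disjoint sets of size $m$ among them. In each coset of $\Omega$, use $k$ of these sets to find rainbow matchings from $V_{j-1}$ to $V_j$ for $1\le j\le k$, and then delete the vertices of $F$. With $\delta=N^{-1/20}$, the result in each coset is a union of disjoint paths with at most $(k+1)(1+\delta)m$ vertices and at least $k(1-4\delta)m-O(1)$ edges. So there are $O(n^{0.95})$ paths, and all but $O(n^{0.95})$ of the available colours have been used.

Starting from the end of the flexible part, use Lemma~\ref{lem:connect} repeatedly to pass through all these paths in $H$ and arrive at $1$. If $e=2$, continue along the edge $1\to x_0$, and then pass through all the paths in $x_0H$. In each application we forbid $F$, the letters of the switch, and the vertices and colours of earlier connections. These number $O(n^{0.951})$, as required. Let $y_0$ be the endpoint. All vertices used so far lie in $F\cup(\Omega\setminus V_T)$.

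\smallskip
\noindent\emph{The tail.} Let $c_1,\ldots,c_u$ be the unused colours of $S$ that belong neither to the switch nor to a pair of $\mathcal P$. Then
\[
u\le|J|+|D|+O(n^{0.95})\le\ell-2 .
\]
We choose flexible pairs $(a_1,b_1),\ldots,(a_\ell,b_\ell)$ in turn. Let $\sigma_1$ be empty, and put $\sigma_{i+1}=b_ic_i$ for $1\le i\le u$ and $\sigma_{i+1}=b_i$ for $u<i<\ell$. In step $i$ we append $a_i\sigma_i$ and move from $y_{i-1}$ to $y_i=y_{i-1}a_i\sigma_i$. Here $(a_i,b_i)$ is a new pair that fits $(y_{i-1},\sigma_i)$, chosen so that
\begin{itemize}
\item none of its vertices \eqref{eq:fit} lies in $F$ or in the part of the tail already built;
\item $b_ic_i\ne1$ if $i\le u$, so that $\sigma_{i+1}$ is self-avoiding;
\item $y_ig\notin F$.
\end{itemize}
These requirements exclude $O(\ell)$ pairs, so a choice exists by (c).

By Lemma~\ref{lem:template}, the $3t$ pairs of $\mathcal P$ not chosen for the tail can be matched to the $3t$ gaps. Fill the gaps accordingly. We obtain a rainbow path from $v_0$ to $y_\ell$ that meets $F_0$ only in $v_0$. Its colour word $\Pi$ uses every element of $S$ except $b_\ell$ and the letters of the switch.

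For $j=1,2$, consider the ordering $b_\ell\,\omega_j\,\Pi$, placed so that $\Pi$ starts at $v_0$. The vertices along $\omega_j$ are distinct and lie in $F_0$. The first vertex is $z_j=v_0\omega_j^{-1}b_\ell^{-1}$. By the choice of the last pair, $z_j$ differs from all other vertices, except possibly the two added in the last step, $y_{\ell-1}a_\ell$ and $y_\ell$. If $z_j=y_{\ell-1}a_\ell$, then
\[
y_{\ell-1}g=y_{\ell-1}a_\ell b_\ell=v_0\omega_j^{-1}\in F,
\]
which was excluded in step $\ell-1$. So only the first and last vertices can coincide, and Observation~\ref{obs:switch} gives a path ordering.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An exceptional set has no path ordering. Let $S$ be a set of sufficiently large size $n$ that is not exceptional.

\smallskip\noindent\emph{Case 1: $S$ is diffuse.} Proposition~\ref{prop:diffuse} gives a path ordering.

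\smallskip\noindent\emph{Case 2: $S$ is not diffuse.} Take $H$ from Lemma~\ref{lem:structure}. If $S\subseteq H$ and $n\ge|H|-|H|^{1-\eps}$, then Theorem~\ref{thm:verydense} gives a path ordering. Otherwise Proposition~\ref{prop:dense} does.
\end{proof}

For Corollary~\ref{cor:torsion}, we treat small sets by the rectification argument of Kravitz~\cite{Kravitz}; see also~\cite{BK}.

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
Take $C$ to be an integer and put $C'=C!$. By Theorem~\ref{thm:main}, we may assume that $S=\{s_1,\ldots,s_n\}$ with $n<C$. Call $e\in\{0,\pm1\}^n$ a \emph{relation} if $\sum_ie_is_i=0$. Suppose that $e\in\{0,\pm1\}^n$ lies in the real span of the relations. By Cramer's rule, $de$ is an integer combination of relations for some $1\le d\le n!$. The hypothesis on orders then shows that $e$ is a relation. Hence a generic real vector orthogonal to all relations consists of $n$ distinct nonzero numbers with the same zero-sum subsets as $S$. We may therefore assume that $S\subset\mathbb R$.

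We claim that two finite sets $P,N$ of positive reals with different sums have orderings with no common nonempty prefix sum. This is clear if one of them is empty. Otherwise, suppose that $P$ has the larger sum. Some $p\in P$ leaves the two sums different when it is removed. Order $P\setminus\{p\}$ and $N$ by induction, and put $p$ last.

Apply the claim to the positive elements of $S$ and the absolute values of its negative elements. List the positive elements in reverse order, followed by the negative elements in order. No nonempty interval has sum zero, so this is a path ordering.
\end{proof}

\end{document}
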